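\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[margin=1in]{geometry}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\opH}{H}
\newcommand{\bsp}{\boldsymbol{\mathcal P}}
\newcommand{\bsi}{\boldsymbol{I}}
\newcommand{\calP}{\mathcal P}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calS}{\mathcal S}
\newcommand{\D}{\mathbf D}
\newcommand{\T}{\mathbb T}
\newcommand{\bG}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\m}{\mathrm m}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Frobenius twists of superfunctors]{Frobenius twists of strict polynomial superfunctors\\ and cohomological finite generation for supergroups}
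\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the extension groups between any two Frobenius-twisted strict polynomial superfunctors, with their cup and Yoneda products, in terms of untwisted ordinary strict polynomial functors. This extends calculations of Drupieski and Kujawa from exponential functors to all functors. The additive statement for the even twist was conjectured by Giordano. We deduce the existence of universal classes for $GL_{m|n}$, and we extend the finite generation theorem of Touz\'e and van der Kallen to supergroup schemes in odd characteristic.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Fix a field $k$ of characteristic $p \geq 3$ and an integer $r \geq 1$. Extensions between Frobenius twists in the category $\calP$ of strict polynomial functors were first computed by Friedlander and Suslin \cite{FS}, who found the algebra $E_r = \Ext_\calP^\bullet(I^{(r)},I^{(r)})$. Franjou, Friedlander, Scorichenko, and Suslin \cite{FFSS} then treated exponential functors. The general answer,
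\[
\Ext_\calP^\bullet(F^{(r)},G^{(r)}) \cong \Ext_\calP^\bullet(F,G(E_r \otimes -)),
\]
was conjectured by Touz\'e \cite{T12} and established in work of Cha\l upnik \cite{C15} and Touz\'e \cite{T13}; see also \cite{vdK}. It is closely tied to Touz\'e's universal classes \cite{T10}, on which the cohomological finite generation theorem for reductive groups \cite{TvdK} depends.

In Axtell's category $\bsp$ of strict polynomial superfunctors \cite{Ax}, the Frobenius twist has an even and an odd summand, $\bsi^{(r)} = \bsi_0^{(r)} \oplus \bsi_1^{(r)}$. Thus $F \in \calP$ has two twists $F_a^{(r)} = F \circ \bsi_a^{(r)}$. Drupieski \cite{D16} computed the Yoneda algebra of $\bsi^{(r)}$ and deduced cohomological finite generation for finite supergroup schemes. Using superized Troesch complexes, Drupieski and Kujawa \cite[Theorem 5.1.2]{DK} computed the extensions from twisted divided powers to twisted symmetric and exterior powers. They predicted similar results for other pairs of exponential functors \cite[Remark 5.3.1]{DK}.

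Giordano \cite[Conjecture 1.1]{G2} then conjectured, for all $F,G \in \calP$, a natural isomorphism
\begin{equation} \label{eq:conjecture}
\Ext_{\bsp}^\bullet(F_0^{(r)},G_0^{(r)}) \cong \Ext_\calP^\bullet(F,G(E_\ev \otimes -)), \qquad E_\ev = \Ext_{\bsp}^\bullet(\bsi_0^{(r)},\bsi_0^{(r)}).
\end{equation}
His papers \cite{G1,G2} treat the case where one functor is additive, the case where the higher extension groups on the right vanish, and cohomological degrees below $2p^{2r-1}$. The subject is also that of his thesis \cite{G3}, which we have not consulted; our comparisons are with \cite{G1,G2}.

\subsection{Main results}

Let $\calQ$ be the category of strict polynomial functors on superspaces that are required to act only on even linear maps. These are ordinary strict polynomial functors of the two variables $X_0,X_1$, with $\mathbb Z_2$-graded values. Each $F \in \calQ$ has a twist $F^{(r)} \in \bsp$. The twists of arbitrary superfunctors are of this form, and so are the $F_a^{(r)}$. Consider the commutative algebra
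\begin{equation} \label{eq:E}
E = k[e_1,\ldots,e_r,c]/(e_1^p,\ldots,e_{r-1}^p,\ e_r^p - c^2), \qquad \deg e_i = 2p^{i-1}, \quad \deg c = p^r,
\end{equation}
made into a superspace by reducing degrees modulo $2$. Write $G_E^t$ for the weight-$t$ summand of $G(E \otimes -)$, and $\Pi$ for parity change. Our main result, Theorem \ref{thm:main}, gives for all $F,G \in \calQ$ with finite-dimensional values, and for all $n$, a natural isomorphism
\begin{equation} \label{eq:main}
\Ext_{\bsp}^n(F^{(r)},G^{(r)}) \cong \bigoplus_{s+t=n} \Ext_\calQ^s(F,\Pi^t G_E^t).
\end{equation}
The isomorphism preserves cup products, and it carries Yoneda products to the products induced by composition in $\calQ$ and multiplication in $E$.

Conjecture \eqref{eq:conjecture} is the special case of \eqref{eq:main} in which both functors depend only on $X_0$ (Corollary \ref{cor:one-variable}). We also obtain the groups asked for in \cite[Remark 5.3.1]{DK} (Corollary \ref{cor:exponential}). As a sample of the multiplicative information, the Yoneda algebra of $S_0^{d(1)}$ is a polynomial ring on generators of degrees $2,4,\ldots,2d$ (Corollary \ref{cor:Schur}).

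The construction also produces super analogues of Touz\'e's classes (Theorem \ref{thm:classes}). With them we prove the following (Theorem \ref{thm:CFG}). Let $\bG$ be an affine supergroup scheme of finite type over $k$. Then $\opH^\bullet(\bG,A)$ is finitely generated for every finitely generated commutative $\bG$-superalgebra $A$ if and only if the even subgroup $\bG_\ev$ has finitely generated rings of invariants. In particular, finite generation holds for $GL_{m|n}$, $OSp_{m|2n}$, $Q_n$, and $P_n$.

The outline of the proof of \eqref{eq:main} comes from the classical case. The use of the derived adjoint of the twist is Cha\l upnik's idea \cite{C15}. The plan of parameterizing a formal complex, and then removing the Frobenius twist that appears on the parameter, is taken from \cite{T13,vdK}. Those papers remove the twist by means of the injectivity of twisting on extension groups. We use the Steinberg module directly, which removes the twist canonically and so keeps track of products. Our computational input is the case $j=r$ of \cite[Theorem 5.1.2]{DK} for symmetric powers.

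\subsection{Future directions}

Theorem \ref{thm:main} describes the full subcategory of the derived category of superfunctors whose objects are twists of complexes. To describe the triangulated category that it generates, one would like to know that the differential graded endomorphism algebra of a twisted injective is formal. That is not proved here.

\subsection{Structure of the paper}

Section \ref{sec:prelim} fixes notation and records the results we quote about superfunctors. The main theorem is stated and proved in Section \ref{sec:main}. Section \ref{sec:calculations} specializes it to functors of one variable, and Section \ref{sec:supergroups} treats supergroup schemes.

\subsection{Conventions}

Put $q = p^r$. The homogeneous parts of a superspace $X$ are $X_0$ and $X_1$, and such subscripts are read modulo $2$. The symbols $S^d$, $\Lambda^d$, $\Gamma^d$ always denote the ordinary, non-super constructions. Complexes are bounded below, and $\D(-)$ is the bounded below derived category. Interchanging elements of cohomological degrees $s,t$ and superdegrees $a,b$ in a tensor product of complexes introduces the sign $(-1)^{st+ab}$.

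\section{Preliminaries on twisted superfunctors} \label{sec:prelim}

\subsection{The categories}

Let $\calS = \bigoplus_n \calS_n$ be the abelian category of strict polynomial superfunctors and even homomorphisms \cite[\S2.1]{DK}. Consider also the category whose objects are finite-dimensional superspaces and whose morphism spaces are $\Gamma^d(\Hom_k(X,X')_0)$. Let $\calQ_d$ be the category of linear functors from it to the category of superspaces and even maps, and put $\calQ = \bigoplus_d \calQ_d$. Our constructions are made one polynomial degree at a time and extended additively.

In both categories we allow infinite-dimensional values. This does not change extension groups, since each $\calS_n$ and $\calQ_d$ is then the category of all modules over a finite-dimensional algebra. A complex is \emph{of finite type} if its terms have finite-dimensional values. The even and odd parts of $\Ext^n_{\bsp}(Y,Y')$ are $\Hom_{\D(\calS)}(Y,Y'[n])$ and $\Hom_{\D(\calS)}(Y,\Pi Y'[n])$, and we define $\Ext_\calQ^n$ in the same way. Superspaces are regarded as constant functors, so shift and parity change are tensor products with constant complexes.

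\subsection{Basic constructions}

\subsubsection{Frobenius twists}

The functor $\bsi^{(r)}$ takes morphisms to even linear maps \cite[\S2.2.7]{DK}. Precomposition with it therefore defines an exact symmetric monoidal functor
\[
\Phi : \calQ \to \calS, \qquad \Phi F = F^{(r)},
\]
which multiplies polynomial degrees by $q$. A superfunctor restricts to an object of $\calQ$, and its twist is $\Phi$ of that restriction. For $F \in \calP_d$ and $a \in \{0,1\}$, let $F_a(X) = F(X_a)$, placed in superdegree $ad$. Then $\Phi F_a$ is the functor $F_a^{(r)}$ of \cite{DK}.

\subsubsection{Parameterized functors} \label{sss:parameters}

A \emph{parameter space} is a finite-dimensional superspace $U$ with a fixed homogeneous basis. The basis identifies $U^{(r)}$ with $U$. The operation $F \mapsto F_U = F(U \otimes -)$ is exact and symmetric monoidal on both $\calS$ and $\calQ$. It satisfies $(F_U)_{U'} = F_{U \otimes U'}$ and $(\Phi F)_U = \Phi(F_U)$. An even linear map $g : U \to U'$ induces $F_g : F_U \to F_{U'}$, naturally in $F$. If the matrix of $g$ has entries in $\mathbb F_p$, then $(\Phi F)_g = \Phi(F_g)$.

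\emph{Parameter spaces are always permuted and contracted without signs.} These operations are even linear maps defined over $\mathbb F_p$, so the previous paragraph applies to them. In particular, the maps $k \to U^* \otimes U$ and $U \otimes U^* \to k$ make $(-)_{U^*}$ left adjoint to $(-)_U$, compatibly with $\Phi$.

\subsubsection{Projectives and injectives}

Define objects of $\calQ_d$ with purely even values by
\[
P_V^d(X) = \Gamma^d(\Hom_k(V,X)_0), \qquad J^d(X) = S^d(X_0).
\]
The functor $P_V^d$ is projective and represents evaluation at $V$. Dually, the functors $J_W^d(X) = S^d((W \otimes X)_0)$ and their parity changes are injective and cogenerate $\calQ_d$. We write $\m$ for the multiplication maps of symmetric powers.

\subsubsection{Equivariant objects}

Let $W$ be a parameter space and put $H = H_W = GL(W_0) \times GL(W_1)$. Let $\Fr : H \to H$ raise matrix entries to the $q$-th power. Write $\calS^H$ and $\calQ^H$ for the categories of objects with a rational $H$-action. Parameterization by $W$ takes values in these categories, and
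\begin{equation} \label{eq:twisted-parameter}
(\Phi F)_W = \Fr^* \Phi(F_W) \quad \text{in } \calS^H.
\end{equation}

View $J_W^d(X)$ as the space of degree-$d$ polynomials on $\Hom_k(X,W^*)_0$, with $w \otimes x$ acting as $f \mapsto f(x)(w)$. For $G \in \calQ_d$, sending $y \in G(X)$ to the polynomial $f \mapsto G(f)(y)$ defines
\[
\kappa = \kappa_G^W : G \to G(W^*) \otimes J_W^d.
\]
This is a morphism in $\calQ^H$ when $H$ acts trivially on $G$, and it is natural in $G$. The map $\kappa_{G \otimes G'}$ is obtained from $\kappa_G \otimes \kappa_{G'}$ by applying $\m$. Call $W$ \emph{large} (for $d$) if $\dim W_0, \dim W_1 \geq d$.

\begin{lemma} \label{lem:kappa}
Let $G$ be a complex in $\calQ_d$, let $W$ be large, and give $Y \in \D(\calS)$ the trivial $H$-action. Then composition with $\Phi\kappa$ is a bijection
\[
\Hom_{\D(\calS)}(Y,\Phi G) \to \Hom_{\D(\calS^H)}(Y, G(W^*) \otimes \Phi(J_W^d)).
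\]
\end{lemma}

\begin{proof}
By \cite[Corollary 3.13]{FS}, evaluation on $k^n$ identifies extension groups in $\calP_d$ with rational $GL_n$-extension groups when $n \geq d$. The two-variable version follows, by the K\"unneth formula for external tensor products and by resolutions in general. For a single functor $G$ we get
\[
\opH^\bullet(H, G(W^*) \otimes J_W^d(X)) = \Ext_H^\bullet(P_X^d(W^*),G(W^*)) = \Ext_\calQ^\bullet(P_X^d,G) = G(X),
\]
and this identification is given by $\kappa$. Derived $H$-invariants in $\calS^H$ are computed pointwise, by the Hochschild complex. Hence, for any complex $G$, the map $\Phi\kappa$ identifies $\Phi G$ with the derived invariants of $G(W^*) \otimes \Phi(J_W^d)$. Taking derived invariants is right adjoint to imposing the trivial action, which gives the lemma.
\end{proof}

\subsection{Known extension groups} \label{ss:known}

Let $L_t$ be a copy of $k$ placed in cohomological degree $t$ and superdegree $t$. Identify $L_t \otimes L_u$ with $L_{t+u}$ using the basis vectors. The symmetry $L_t \otimes L_u \to L_u \otimes L_t$ is then the identity, since the two signs cancel. This is why no signs appear in our product formulas.

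Put $A_0 = \bsi_0^{(r)} = \Phi J^1$ and $A_1 = \Pi \bsi_1^{(r)}$. Both have purely even values, and parameterization by an odd line interchanges them. Define
\[
E^t = \Hom_{\D(\calS)}(A_t \otimes L_t, A_0), \qquad E = \bigoplus_{t \geq 0} E^t.
\]
Since $A_t \otimes L_t \cong \bsi_t^{(r)}[-t]$, \cite[Theorem 4.3.1]{DK} says that $E$ is all of $\Ext_{\bsp}^\bullet(\bsi^{(r)},\bsi_0^{(r)})$. It also says that $E^t$ is one-dimensional if $t$ is even or $t \geq q$, and is zero otherwise. Fix a homogeneous basis of $E$ containing $1$. When $E$ is used as a parameter, $E^t$ is given superdegree $t$.

For $b \in E^u$, let $b^{[t]} : A_{t+u} \otimes L_u \to A_t$ be the parameterization of $b$ by a line of superdegree $t$. Make $E$ an algebra by setting, for $a \in E^t$,
\begin{equation} \label{eq:product}
ab = a \circ (b^{[t]} \otimes 1_{L_t}).
\end{equation}
Write $b^\Pi$ for the conjugate of $b$ by parity change. Then $ab$ is the Yoneda product $a \circ b$ if $t$ is even, and $a \circ b^\Pi$ if $t$ is odd, up to a sign when $t$ and $u$ are both odd. By \cite[Theorem 4.4.6]{DK}, $E$ therefore has the presentation \eqref{eq:E}, except that the last relation reads $c^2 = \nu e_r^p$ for some $\nu \neq 0$. Replacing $e_r$ by $\nu e_r$ and $c$ by $\nu^{(p-1)/2}c$ removes the scalar.

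We need two further results. By \cite[Theorem 5.1.2]{DK} with $j=r$, cup products induce isomorphisms
\begin{equation} \label{eq:DK}
S^d\big(\Ext_{\bsp}^\bullet(\bsi_a^{(r)},\bsi_0^{(r)})\big) \cong \Ext_{\bsp}^\bullet(\Gamma_a^{d(r)},S_0^{d(r)}) \qquad (a=0,1).
\end{equation}
By \cite[Theorem 3.4.2]{D16}, for $Y \in \calS_{dq}$ and $Y' \in \calS_{d'q}$ with finite-dimensional values, tensor product followed by $\m$ is an isomorphism
\begin{equation} \label{eq:exponential}
\Ext_{\bsp}^\bullet(Y,S_0^{d(r)}) \otimes \Ext_{\bsp}^\bullet(Y',S_0^{d'(r)}) \cong \Ext_{\bsp}^\bullet(Y \otimes Y',S_0^{d+d'(r)}).
\end{equation}

\subsection{Parameterization by $E$}

The grading of $E$ decomposes $G(E \otimes -)$ into weight summands $G_E^t$. The summand of weight $t$ involves only the finite-dimensional space $E^{\leq t}$. For complexes $G$ in $\calQ$ and $Y$ in $\calS$, set
\[
\T G = \bigoplus_{t \geq 0} G_E^t \otimes L_t, \qquad \T Y = \bigoplus_{t \geq 0} Y_E^{qt} \otimes L_t.
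\]
These functors are exact, and $\T\Phi = \Phi\T$ because twisting multiplies weights by $q$. On $\calQ$ the functor $\T$ is symmetric monoidal, since the symmetry of the $L_t$ is trivial. On $\calS$ there is a natural inclusion $\T Y \otimes \T Y' \to \T(Y \otimes Y')$, which is an isomorphism for twisted complexes. Thus $\T(f \otimes f') = \T f \otimes \T f'$ for all morphisms $f,f'$ in $\D(\calS)$ between twisted complexes.

For a parameter space $U$, we identify $\T(G_U)$ with $(\T G)_U$ by interchanging $U$ and $E$, and likewise in $\calS$. On $\calQ$ there are monoidal natural transformations
\[
\eta : G \to \T G, \qquad \mu : \T\T G \to \T G, \qquad \sigma : \T\T G \to \T\T G.
\]
They are induced by the unit of $E$, the product of $E$, and the interchange of the two copies of $E$ in $G(E \otimes E \otimes -)$. The second copy belongs to the outer $\T$.

\section{Extensions between Frobenius twists} \label{sec:main}

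\subsection{Setup}

The rest of this section is devoted to the following result.

\begin{theorem} \label{thm:main}
There are morphisms $\theta_G : \Phi\T G \to \Phi G$ in $\D(\calS)$, natural in $G \in \D(\calQ)$, with the following properties.
\begin{enumerate}
\item $\theta_{G \otimes G'} = \theta_G \otimes \theta_{G'}$, and $\theta$ is the identity on constant complexes.
\item $\theta_G \circ \Phi\eta = 1$ and $\theta_G \circ \theta_{\T G} = \theta_G \circ \Phi\mu$.
\item If $G$ is of finite type, then for every $F \in \D(\calQ)$ the map
\[
\Theta : \Hom_{\D(\calQ)}(F,\T G) \to \Hom_{\D(\calS)}(F^{(r)},G^{(r)}), \qquad x \mapsto \theta_G \circ \Phi x,
\]
is an isomorphism.
\end{enumerate}
\end{theorem}

Applying (3) to $G[n]$ and $\Pi G[n]$ gives \eqref{eq:main}. Parts (1) and (2), with the naturality of $\theta$, give
\begin{equation} \label{eq:products}
\Theta(x) \otimes \Theta(x') = \Theta(x \otimes x'), \qquad \Theta(y) \circ \Theta(x) = \Theta(\mu \circ \T y \circ x).
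\end{equation}
The second formula describes Yoneda products. The first describes cup products, since a cup product is a tensor product composed with a comultiplication and a multiplication.

\subsection{The case of symmetric powers}

We have $\Phi\T J^1 = \bigoplus_t E^t \otimes A_t \otimes L_t$, where $E^t$ now appears as an ordinary multiplicity space. Let $\ve^1 : \Phi\T J^1 \to \Phi J^1$ be the tautological morphism, whose component at $a \in E^t$ is $a$. Put $\ve^0 = 1$.

\begin{proposition} \label{prop:symmetric}
These extend to a family of morphisms $\ve = \ve^d : \Phi\T J^d \to \Phi J^d$ such that:
\begin{enumerate}
\item for each $F \in \D(\calQ_d)$, the map $x \mapsto \ve \circ \Phi x$ is a bijection from $\Hom(F,\T J^d)$ to $\Hom(\Phi F,\Phi J^d)$;
\item $\ve^{d+d'} \circ \Phi\T\m = \Phi\m \circ (\ve^d \otimes \ve^{d'})$;
\item $\ve \circ \Phi\eta = 1$ and $\ve \circ \T\ve \circ \Phi\sigma = \ve \circ \Phi\mu$.
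\end{enumerate}
\end{proposition}

\begin{proof}
The functor $\Phi : \calQ_d \to \calS_{dq}$ is exact and preserves direct sums, so it has a right adjoint $\Psi$. The derived functor $R\Psi$ is right adjoint to $\Phi$ on derived categories, and
\[
\opH^\bullet(R\Psi Y)(V) = \Ext_{\bsp}^\bullet(\Phi P_V^d,Y).
\]
Let $\beta : (\T J^1)^{\otimes d} \to R\Psi\Phi J^d$ be adjoint to $\Phi\m \circ (\ve^1)^{\otimes d}$. It is invariant under permutations of the factors. Its source has zero differential, and has coinvariants $\T J^d$ because $\T$ is exact and symmetric monoidal. So $\opH^\bullet(\beta)$ factors through a map of graded functors
\[
\bar\beta : \T J^d \to \opH^\bullet(R\Psi\Phi J^d).
\]

We claim that $\bar\beta$ is an isomorphism. (For purely even $V$, this calculation appears in \cite[\S4]{G2}.) We have $(\T J^1)(V) = \Ext_{\bsp}^\bullet(\Phi P_V^1,\Phi J^1)$. By Yoneda's lemma, the value of $\opH^\bullet(\beta)$ at $V$ is the cup product
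\[
\Ext_{\bsp}^\bullet(\Phi P_V^1,\Phi J^1)^{\otimes d} \to \Ext_{\bsp}^\bullet(\Phi P_V^d,\Phi J^d).
\]
Choose a homogeneous basis of $V$, with superdegrees $a_1,\ldots,a_l$. Up to parity changes of the factors, $\Phi P_V^d$ is the direct sum of the functors $\bigotimes_i \Gamma_{a_i}^{d_i(r)}$ with $\sum_i d_i = d$. Parity changes alter products of homogeneous classes only by signs. By \eqref{eq:DK} and \eqref{eq:exponential}, the cup product is therefore onto, and its target has the graded dimension of $S^d((E \otimes V)_0)$. So in each degree $\bar\beta(V)$ is a surjection between spaces of equal finite dimension. This proves the claim.

The complex $\T J^d$ consists of injectives and has zero differential. Consequently,
\begin{equation} \label{eq:rigid}
\text{a morphism $F \to \T J^d$ in $\D(\calQ)$ is the same as a graded map $\opH^\bullet(F) \to \T J^d$.}
\end{equation}
Thus $\bar\beta^{-1}$ comes from a unique morphism $R\Psi\Phi J^d \to \T J^d$, which is an isomorphism. Let $\alpha$ be its inverse, and let $\ve^d$ be adjoint to $\alpha$. Then (1) holds. By \eqref{eq:rigid} we also have $\alpha^{-1} \circ \beta = \T\m$, that is,
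\begin{equation} \label{eq:eps-tensor}
\ve^d \circ \Phi\T\m = \Phi\m \circ (\ve^1)^{\otimes d} \quad \text{on } \Phi(\T J^1)^{\otimes d}.
\end{equation}

Suppose $y : F' \to F$ is surjective on cohomology. By (1) and \eqref{eq:rigid}, two morphisms $\Phi F \to \Phi J^d$ are equal once they agree after composition with $\Phi y$. To prove (2), take for $y$ the surjection $(\T J^1)^{\otimes (d+d')} \to \T J^d \otimes \T J^{d'}$ and apply \eqref{eq:eps-tensor}.

To prove (3), take for $y$ the map $\m : (J^1)^{\otimes d} \to J^d$ in the first identity, and $\T\T\m$ in the second. By \eqref{eq:eps-tensor}, each side becomes $\Phi\m$ composed with the $d$-th tensor power of the same expression for $d=1$. For $d=1$ the first identity is clear. On the summand of $\Phi\T\T J^1$ indexed by basis vectors $a \in E^t$ and $b \in E^u$, the two sides of the second identity are $a \circ (b^{[t]} \otimes 1)$ and $ab$. These agree by \eqref{eq:product}.
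\end{proof}

\subsection{Untwisting the parameter}

By \eqref{eq:twisted-parameter}, the parameterized morphism $\ve_W$ is equivariant for the \emph{twisted} action of $H = H_W$. We need a morphism that is equivariant for the untwisted action.

Let $\mathrm{St} = \mathrm{St}_H$ be the simple $H$-module of highest weight $(q-1)\rho$, where $\rho$ is half the sum of the positive roots. Its restriction to $H_{(r)} = \ker(\Fr)$ is absolutely simple and projective \cite[II.3.18, II.10.2]{J}. For morphisms $f,f'$ in $\D(\calS^H)$ with the same source and target, write
\[
f \sim f' \quad \text{if} \quad 1_{\mathrm{St}} \otimes f = 1_{\mathrm{St}} \otimes f'.
\]

Call a parameter space $Z$ \emph{admissible} for $W$ if its basis is partitioned into blocks of constant superdegree, each spanning a copy of $W_0$, a copy of $W_1$, or a line, and if each nonzero $W_i$ occurs at least once. Let $H_W$ act on $Z$ block by block, trivially on the extra lines. This gives a homomorphism $H_W \to H_Z$ that commutes with $\Fr$. The examples we need are $W \oplus W'$, and $W \otimes U^*$ with $U \neq 0$.

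\begin{lemma} \label{lem:Steinberg}
\begin{enumerate}
\item The relation $\sim$ is preserved by composition, by tensor products, and by the functors $(-)_U$ and $\T$.
\item For each $f : \Fr^*Y \to \Fr^*Y'$ in $\D(\calS^H)$, there is a unique $g : Y \to Y'$ with $f \sim \Fr^*g$.
\item If $Z$ is admissible for $W$, then restriction from $H_Z$ to $H_W$ preserves $\sim$.
\item If $f \sim f'$, then $f$ and $f'$ have the same image in $\D(\calS)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For tensor products, move $\mathrm{St}$ next to each factor in turn. The other assertions hold because $\mathrm{St} \otimes -$ is a functor that commutes with $(-)_U$ and $\T$.

(2) This is the usual Steinberg block argument; compare \cite[II.10.5]{J}. Identify $H/H_{(r)}$ with $H$ through $\Fr$. The exact functor $Y \mapsto \mathrm{St} \otimes \Fr^*Y$ on $\calS^H$ has the right adjoint $\Hom_{H_{(r)}}(\mathrm{St},-)$. This adjoint is exact by projectivity, and the unit of the adjunction is an isomorphism by absolute simplicity. The adjunction passes to derived categories, where its unit is still an isomorphism. So $\mathrm{St} \otimes \Fr^*(-)$ is fully faithful on $\D(\calS^H)$, which gives (2).

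(3) It suffices to find an $H_W$-module $M$ such that $\mathrm{St}_{H_W}$ is a direct summand of $M \otimes \mathrm{St}_{H_Z}$. Let $L \subseteq H_Z$ be the block diagonal Levi subgroup. The weight space of $\mathrm{St}_{H_Z}$ for the center of $L$ that contains the highest weight vector is a simple $L$-module \cite[II.2.11]{J}. It is therefore $\mathrm{St}_L$ tensored with a character. Up to a character, this summand restricts to $H_W$ as
\[
\mathrm{St}_{GL(W_0)}^{\otimes n_0} \otimes \mathrm{St}_{GL(W_1)}^{\otimes n_1}, \qquad n_0,n_1 \geq 1.
\]
Every finite-dimensional module $V$ is a summand of $V \otimes V^* \otimes V$, and hence of $V^{\otimes n} \otimes (V^*)^{\otimes (n-1)}$ for all $n \geq 1$. This provides $M$.

(4) When the action is forgotten, $1_{\mathrm{St}} \otimes f$ is a nonempty direct sum of copies of $f$.
\end{proof}

By \eqref{eq:twisted-parameter} and Lemma \ref{lem:Steinberg}(2), there is a unique morphism in $\D(\calS^{H_W})$
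\[
\vt_W = \vt_W^d : \Phi\T(J_W^d) \to \Phi(J_W^d) \qquad \text{such that} \qquad \Fr^*\vt_W \sim \ve_W.
\]

\begin{lemma} \label{lem:vartheta}
The following identities hold in $\D(\calS^{H_W})$.
\begin{enumerate}
\item $\vt_W^{d+d'} \circ \Phi\T\m = \Phi\m \circ (\vt_W^d \otimes \vt_W^{d'})$, and $\vt_W^0 = 1$.
\item $\vt_W \circ \Phi\eta = 1$ and $\vt_W \circ \T\vt_W \circ \Phi\sigma = \vt_W \circ \Phi\mu$.
\item Let $Z$ be admissible for $W$, and let $U$ be a parameter space with trivial action. If $g : Z \otimes U \to W$ is an even $H_W$-map defined over $\mathbb F_p$, then
\[
\vt_W \circ \Phi\T(J_g^d) = \Phi(J_g^d) \circ (\vt_Z)_U.
\]
\end{enumerate}
Moreover, $\vt_W$ and $\ve_W$ have the same image in $\D(\calS)$.
\end{lemma}

\begin{proof}
By the uniqueness in Lemma \ref{lem:Steinberg}(2), it is enough to apply $\Fr^*$ and check each identity up to $\sim$. By parts (1) and (3) of that lemma, we may then replace $\Fr^*\vt_W$ by $\ve_W$ and $\Fr^*\vt_Z$ by $\ve_Z$. Now (1) and (2) become parts (2) and (3) of Proposition \ref{prop:symmetric}, parameterized by $W$. Identity (3) becomes the statement that $\ve$ commutes with the natural transformation $(-)_g : (-)_{Z \otimes U} \to (-)_W$ of functors $\D(\calS) \to \D(\calS^{H_W})$. The last assertion is Lemma \ref{lem:Steinberg}(4).
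\end{proof}

\subsection{The general case}

We now prove Theorem \ref{thm:main}. Let $G$ be a complex in $\calQ_d$.

\subsubsection{Definition of the morphism}

Choose a large $W$. By Lemma \ref{lem:kappa}, there is a unique $\theta_G : \Phi\T G \to \Phi G$ such that
\begin{equation} \label{eq:theta}
\Phi\kappa_G^W \circ \theta_G = (1_{G(W^*)} \otimes \vt_W) \circ \Phi\T\kappa_G^W \qquad \text{in } \D(\calS^{H_W}).
\end{equation}
By uniqueness, $\theta_G$ is natural for chain maps. It is then natural for inverses of quasi-isomorphisms as well, and so on $\D(\calQ_d)$.

Now let $W$ be arbitrary, and suppose $Z = W \oplus W'$ is large. Let $\iota : W \to Z$ be the inclusion and $g : Z \to W$ the projection. Then
\[
\kappa_G^W = (G(\iota^*) \otimes J_g^d) \circ \kappa_G^Z.
\]
Restrict equation \eqref{eq:theta} for $Z$ to $H_W$, and compose with $G(\iota^*) \otimes \Phi(J_g^d)$. By Lemma \ref{lem:vartheta}(3) with $U=k$, the morphism defined using $Z$ satisfies \eqref{eq:theta} for $W$. Comparing two large spaces with their direct sum, we see that $\theta_G$ is independent of the choice made. We also see that \eqref{eq:theta} holds for every $W$, large or not.

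Take $G = J^d$, let $W$ be an even line, and forget the action. Then $\kappa$ is the identity, so
\begin{equation} \label{eq:theta-eps}
\theta_{J^d} = \ve^d.
\end{equation}

\subsubsection{Compatibility with tensor products}

Let $G'$ have degree $d'$, and let $W$ be large for $d+d'$. Tensor together the equations \eqref{eq:theta} for $G$ and $G'$, and compose with $\Phi\m$. By Lemma \ref{lem:vartheta}(1), the result says that $\theta_G \otimes \theta_{G'}$ satisfies the equation defining $\theta_{G \otimes G'}$. In degree zero, both $\kappa$ and $\vt_W$ are identities. This proves part (1). In particular, $\theta$ commutes with shifts and with $\Pi$.

\subsubsection{Compatibility with parameters}

We claim that for every parameter space $U \neq 0$,
\begin{equation} \label{eq:theta-U}
\theta_{G_U} = (\theta_G)_U.
\end{equation}
Let $W$ be large. Put $Z = W \otimes U^*$, so that $Z^* = U \otimes W^*$, and let $g : Z \otimes U \to W$ be the contraction. On polynomials, $J_g^d$ is restriction along the map $f \mapsto 1_U \otimes f$ from $\Hom_k(X,W^*)_0$ to $\Hom_k(U \otimes X,Z^*)_0$. Hence
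\[
\kappa_{G_U}^W = (1 \otimes J_g^d) \circ (\kappa_G^Z)_U.
\]
Take equation \eqref{eq:theta} for $G$ and $Z$, parameterize it by $U$, restrict it to $H_W$, and compose with $1 \otimes \Phi(J_g^d)$. By Lemma \ref{lem:vartheta}(3), the result says that $(\theta_G)_U$ satisfies the equation defining $\theta_{G_U}$. This proves the claim.

\subsubsection{Compatibility with composition}

Apply \eqref{eq:theta-U} to the spaces $U = E^{\leq n}$, pass to weight summands, and tensor with the $L_t$. Since a morphism out of a direct sum is determined on the summands, we get
\[
\theta_{\T G} = \T\theta_G \circ \Phi\sigma.
\]
Here $\sigma$ is the identification of $\T(G_U)$ with $(\T G)_U$ that was implicit in \eqref{eq:theta-U}. For large $W$, equation \eqref{eq:theta} and Lemma \ref{lem:vartheta}(2) now give
\begin{align*}
\Phi\kappa \circ \theta_G \circ \theta_{\T G}
&= (1 \otimes \vt_W) \circ \T(\Phi\kappa \circ \theta_G) \circ \Phi\sigma \\
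&= \big(1 \otimes (\vt_W \circ \T\vt_W \circ \Phi\sigma)\big) \circ \Phi\T\T\kappa \\
&= \big(1 \otimes (\vt_W \circ \Phi\mu)\big) \circ \Phi\T\T\kappa
= \Phi\kappa \circ \theta_G \circ \Phi\mu.
\end{align*}
They also give $\Phi\kappa \circ \theta_G \circ \Phi\eta = \Phi\kappa$. Lemma \ref{lem:kappa} allows us to cancel $\Phi\kappa$, which proves part (2).

\subsubsection{Bijectivity}

Part (3) says that the morphism $\T G \to R\Psi\Phi G$ adjoint to $\theta_G$ is an isomorphism. First let $G = J_W^d$. By \eqref{eq:theta-eps} and \eqref{eq:theta-U}, we have $\theta_G = \ve_W$. The adjunction of Section \ref{sss:parameters} then identifies $\Theta$ with
\[
\Hom(F_{W^*},\T J^d) \to \Hom(\Phi(F_{W^*}),\Phi J^d), \qquad x \mapsto \ve \circ \Phi x.
\]
This is bijective by Proposition \ref{prop:symmetric}(1).

The complexes $G$ for which the assertion holds are closed under shifts, parity change, cones, and direct summands. They therefore include all bounded complexes of injectives of finite type.

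An arbitrary $G$ of finite type may be replaced by a complex of injectives of finite type. Let $G^{\geq n}$ be the subcomplex of terms in degrees at least $n$. The assertion holds for $G/G^{\geq n}$, and neither $\T(G^{\geq n})$ nor $R\Psi\Phi(G^{\geq n})$ has cohomology below degree $n$. So $\T G \to R\Psi\Phi G$ is an isomorphism on cohomology in degrees below $n-1$. As $n$ is arbitrary, Theorem \ref{thm:main} follows. \qed

\section{Calculations for functors of one variable} \label{sec:calculations}

\subsection{Even and odd twists}

The even part $E_\ev$ of $E$ is one-dimensional in each non-negative even degree, and the odd part of $E$ is $cE_\ev$. Given $a,b \in \{0,1\}$, put $\delta = 0$ if $a=b$, and $\delta = 1$ otherwise.

\begin{corollary} \label{cor:one-variable}
For $F,G \in \calP_d$ and all $n$, there is a natural isomorphism of purely even spaces
\[
\Ext_{\bsp}^n(F_a^{(r)},G_b^{(r)}) \cong \bigoplus_{s+t = n - \delta dq} \Ext_\calP^s(F,G_{E_\ev}^t).
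\]
In particular, Giordano's conjecture \eqref{eq:conjecture} is true.
\end{corollary}

\begin{proof}
The category $\calQ_d$ splits according to bidegree in $(X_0,X_1)$. So the only summand of $(G_b)_E$ that contributes to \eqref{eq:main} is the one depending on $X_a$ alone. That summand is $G(c^\delta E_\ev \otimes X_a)$, and the factor $c^\delta$ raises its weights by $\delta dq$. The parity change in \eqref{eq:main} puts it in superdegree $(b+\delta)d$, which is that of $F_a$.
\end{proof}

Since $F_a^{(r+j)} = (F^{(j)})_a^{(r)}$, the corollary also applies when the two arguments are twisted different positive numbers of times.

\subsection{Exponential functors}

Let each of $F$ and $G$ be one of $\Gamma$, $\Lambda$, $S$, or a Frobenius twist of one of these. Write $F^d$ and $G^d$ for the components of polynomial degree $d$. The series
\[
P(x,z) = \sum_{d,s} \dim \Ext_\calP^s(F^d,G^d)\, x^d z^s
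\]
records the classical groups studied in \cite[\S5]{FFSS}. The next result expresses through it all the groups considered in \cite[Remark 5.3.1]{DK}.

\begin{corollary} \label{cor:exponential}
With this notation,
\[
\sum_{d,n} \dim \Ext_{\bsp}^n(F_a^{d(r)},G_b^{d(r)})\, x^d z^n = \prod_{i \geq 0} P(xz^{2i+\delta q},z).
\]
\end{corollary}

\begin{proof}
The functor $G(E_\ev \otimes -)$ is a tensor product of copies of $G$ indexed by $i \geq 0$, where $G^d$ has weight $2id$ in the $i$-th copy. By \cite[Theorem 1.7]{FFSS}, $\Ext_\calP^\bullet(F,-)$ takes tensor products to tensor products. Now apply Corollary \ref{cor:one-variable}.
\end{proof}

\begin{corollary} \label{cor:Schur}
Let $G = S^d(k^n \otimes -)$. Then, as graded algebras,
\[
\Ext_{\bsp}^\bullet(G_0^{(r)},G_0^{(r)}) \cong \big(M_n(E_\ev)^{\otimes d}\big)^{\mathfrak S_d}.
\]
For $n=r=1$, this is a polynomial algebra on generators of degrees $2,4,\ldots,2d$.
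\end{corollary}

\begin{proof}
Each $G_{E_\ev}^t$ is injective, and $\Hom_\calP(G,G_{E_\ev}) = \Gamma^d \Hom_k(k^n,k^n \otimes E_\ev)$ by Yoneda's lemma. Under this identification, the product $\mu \circ \T y \circ x$ of \eqref{eq:products} is induced by matrix multiplication. For $r=1$ we have $E_\ev = k[e_1]$, so for $n=1$ we get the symmetric polynomials in $d$ variables of degree $2$.
\end{proof}

\section{Cohomology of supergroup schemes} \label{sec:supergroups}

\subsection{Universal classes}

Let $X = k^{m|n}$ and $\g = \Hom_k(X,X)$. Through the $r$-th Frobenius morphism $GL_{m|n} \to GL_m \times GL_n$, the spaces $\g_0^{(r)}$ and $\g_1^{(r)}$ are $GL_{m|n}$-modules. We regard both as purely even. Evaluation at $X$ is an exact symmetric monoidal functor from $\calS$ to rational $GL_{m|n}$-supermodules. For $a \in E^t$, evaluating $a$ and $a^{[1]}$ gives the two components of a class
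\[
a\langle 1 \rangle \in \opH^t(GL_{m|n},\g_t^{(r)}), \qquad \g_t = \Hom_k(X_t,X_0) \oplus \Hom_k(X_{t+1},X_1).
\]
For $a = e_i$ and $a = c$ these are Drupieski's classes \cite{D16}, up to a nonzero scalar on each component. Let $\mathfrak z = \bigoplus_t E^t \otimes \g_t^{*(r)}$, regarded as a purely even module and graded by $t$.

\begin{theorem} \label{thm:classes}
In the derived category of rational $GL_{m|n}$-supermodules there are morphisms
\[
u_d : \bigoplus_t S^d(\mathfrak z)^t \otimes L_t \to k
\]
such that $u_0 = 1$, $u_{d+d'} \circ \m = u_d \otimes u_{d'}$, and the component of $u_1$ at $a \in E^t$ is $a\langle 1 \rangle$. In particular, there are classes
\[
a\langle d \rangle \in \opH^{dt}(GL_{m|n},\Gamma^d(\g_t^{(r)}))
\]
such that comultiplication sends $a\langle d+d' \rangle$ to $a\langle d \rangle \cup a\langle d' \rangle$.
\end{theorem}

\begin{proof}
Take $W = X^*$, so that $H_W \cong GL_m \times GL_n$. Evaluate $\vt_W^d$ at $X$, and restrict along the graph $GL_{m|n} \to GL_{m|n} \times H_W$ of the Frobenius morphism. The result is a morphism
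\[
\bigoplus_t S^d(\mathfrak z)^t \otimes L_t \to S^d(\g_0^{*(r)}).
\]
Evaluation at the identity matrix is an equivariant algebra map $S(\g_0^{*(r)}) \to k$. Composing with it defines $u_d$, and multiplicativity follows from Lemma \ref{lem:vartheta}(1).

It remains to identify $u_1$. In $\D(\calS)$, the component of $\vt_W^1 = \ve_W^1$ at $a$ is $(1_{W_0} \otimes a) \oplus (1_{W_1} \otimes a^{[1]})$. This formula also defines an equivariant morphism. Since $\Ext_{H_W}^s(W_i,W_j) = 0$ for $s>0$, forgetting the action is injective on morphisms $W_i \otimes Y \to W_j \otimes Y'$ when $Y$ and $Y'$ have trivial action. So the formula holds in $\D(\calS^{H_W})$. Evaluating and contracting gives $a\langle 1 \rangle$.
\end{proof}

\subsection{Finite generation}

An affine group scheme of finite type over $k$ has \emph{property (FG)} if its invariants in every finitely generated commutative algebra with rational action are finitely generated. Reductive groups and finite group schemes have this property. Write $\bG_\ev$ for the largest purely even subgroup scheme of a supergroup scheme $\bG$.

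\begin{theorem} \label{thm:CFG}
Let $\bG$ be an affine supergroup scheme of finite type over a field of characteristic $p \geq 3$. The following are equivalent.
\begin{enumerate}
\item $\bG_\ev$ has property (FG).
\item Let $A$ be any finitely generated commutative superalgebra with rational $\bG$-action, and $M$ any finitely generated $A$-supermodule with compatible action. Then $\opH^\bullet(\bG,A)$ is a finitely generated $k$-algebra, and $\opH^\bullet(\bG,M)$ is a finitely generated module over it.
\end{enumerate}
\end{theorem}

From now on $r=1$. We use three published results.
\begin{itemize}
\item[(A)] Touz\'e and van der Kallen \cite[\S1]{TvdK}: statement (2) holds for an ordinary group scheme with property (FG), acting on ordinary commutative algebras and their modules.
\item[(B)] Drupieski \cite[\S5]{D16}, completing \cite{D13}: let $N$ be a closed subgroup of the first Frobenius kernel of $GL_{m|n}$. The restrictions of $e_1\langle 1 \rangle$ and $c\langle 1 \rangle$ define linear maps $\g_0^{*(1)} \to \opH^2(N,k)$ and $\g_1^{*(1)} \to \opH^p(N,k)$. For finite-dimensional $V$, the cohomology $\opH^\bullet(N,V)$ is a finite module over the algebra generated by their images. (This can be checked after extending scalars, so no hypothesis on $k$ is needed.)
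\item[(C)] Masuoka \cite[Theorem 4.5]{M}: there is a $k[\bG_\ev]$-colinear superalgebra isomorphism $k[\bG] \cong k[\bG_\ev] \otimes \Lambda$, where $\Lambda$ is an exterior algebra on finitely many odd generators.
\end{itemize}

Let $R = S(\g_0^{*(1)} \oplus \g_1^{*(1)})$, with the two summands in degrees $2$ and $p$. It is the subalgebra of $S(\mathfrak z)$ corresponding to $e_1$ and $c$. Theorem \ref{thm:classes} gives classes $\gamma_t \in \opH^t(GL_{m|n},(R^t)^*)$. For $N$ as in (B), their restrictions form an algebra homomorphism $\varphi : R \to \opH^\bullet(N,k)$ that extends the two maps in (B). We first extend (B) to larger coefficients by the standard device of Koszul objects.

\begin{lemma} \label{lem:Koszul}
Let $N$ be as in (B), and let $C$ be a finitely generated commutative, purely even $k$-algebra. Let $M$ be a finite $C$-supermodule with a $C$-linear $N$-action. Then $\opH^\bullet(N,M)$ is a finite $C \otimes R$-module.
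\end{lemma}

\begin{proof}
Let $\zeta_1,\ldots,\zeta_l$ be homogeneous generators of $R$, of degrees $t_i>0$. Let $K_i$ be a cone of $\varphi(\zeta_i) : L_{t_i} \to k$, and put $K = K_l \otimes \cdots \otimes K_1$. For any complex $Y$, there is an exact sequence
\begin{equation} \label{eq:Koszul}
0 \to \opH^\bullet(N,Y)/\zeta_i \opH^\bullet(N,Y) \to \opH^\bullet(N,K_i \otimes Y) \to \ker\big(\zeta_i \text{ on } \opH^\bullet(N,Y)\big) \to 0.
\end{equation}
The first map is $R$-linear. The second shifts degrees and commutes with each $\zeta_j$ up to sign.

Let $V$ be finite-dimensional. By (B) and induction using \eqref{eq:Koszul}, $\opH^\bullet(N,K \otimes V)$ is finite over $R$ and is killed by a power of each $\zeta_i$. It is therefore finite-dimensional. Letting $V^*$ run over the finitely many simple supermodules, we see that the minimal injective resolution $I$ of $K$ is bounded, with finite-dimensional terms. So $\opH^\bullet(N,K \otimes M)$, which is the cohomology of $(I \otimes M)^N$, is finite over $C$.

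Now remove the factors $K_i$ one at a time. Put $Y = K_{i-1} \otimes \cdots \otimes K_1 \otimes M$, and suppose that $\opH^\bullet(N,K_i \otimes Y)$ is finite over the noetherian ring $C \otimes R$. Then so is the first term of \eqref{eq:Koszul}. Since $\opH^\bullet(N,Y)$ is bounded below and $t_i>0$, lifts of generators of that term generate $\opH^\bullet(N,Y)$. After $l$ steps we reach $Y=M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CFG}]
Assume (2), and let $B$ be a finitely generated commutative $\bG_\ev$-algebra. By (C), the induced $\bG$-superalgebra is isomorphic to $B \otimes \Lambda$, so it is finitely generated. Its $\bG$-invariants are $B^{\bG_\ev}$. This proves (1).

Conversely, assume (1). Embed $\bG$ in some $GL_{m|n}$. Let $N$ be the kernel of the Frobenius morphism $\bG \to GL_m \times GL_n$, and let $\bar G \cong \bG/N$ be its image; see \cite{M,Z} for quotients. The algebra $k[\bar G]$ is spanned by the $p$-th powers of the even elements of $k[\bG]$. By (C), it maps injectively to $k[\bG_\ev]$. So $\bar G$ is a quotient of $\bG_\ev$, and it has property (FG).

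Let $C \subseteq A$ be spanned by the $p$-th powers of even elements. It is a finitely generated subalgebra over which $A$, and hence $M$, is finite. The $p$-th power map is additive on even elements and kills products of two odd elements. Hence the coaction maps $C$ into $C \otimes k[\bar G]$.

Thus $B = C \otimes R$ is a finitely generated commutative $\bar G$-algebra. Since the $\gamma_t$ are defined over $\bG$, the map $\varphi$ is $\bar G$-equivariant, and it extends to an equivariant algebra map $\psi : B \to \opH^\bullet(N,A)$. Consider the Lyndon--Hochschild--Serre spectral sequences
\[
\mathcal E_2^{s,t}(M) = \opH^s(\bar G,\opH^t(N,M)) \Rightarrow \opH^{s+t}(\bG,M),
\]
which are compatible with pairings of coefficients. By Lemma \ref{lem:Koszul} and (A), the algebra $\opH^\bullet(\bar G,B)$ is finitely generated, and $\mathcal E_2(M)$ is a noetherian module over it. On bihomogeneous elements this action agrees, up to sign, with multiplication through $\psi_* : \opH^\bullet(\bar G,B) \to \mathcal E_2(A)$.

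As in \cite{TvdK}, the universal classes now supply permanent cycles. Let $x \in \opH^s(\bar G,C \otimes R^t)$. It is a permanent cycle in $\mathcal E_2^{s,0}(C \otimes R^t)$, because it lies in the bottom row. The restriction of $\gamma_t$ to $N$ is a permanent cycle in $\mathcal E_2^{0,t}((R^t)^*)$, because it comes from $\bG$. Their product under the pairing
\[
(C \otimes R^t) \otimes (R^t)^* \to C \subseteq A
\]
is $\pm\psi_*(x)$. So the image of $\psi_*$ is a finitely generated subalgebra consisting of permanent cycles.

It follows that $\mathcal E_\infty(M)$ is a subquotient of $\mathcal E_2(M)$ as a bigraded module over this subalgebra, and so is a finite module. The same holds for $M=A$. Hence $\mathcal E_\infty(A)$ is a finitely generated algebra, and $\mathcal E_\infty(M)$ is finite over it. The filtrations on the abutments are finite in each degree, so generators lift. This proves (2).
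\end{proof}

\begin{remark}
Theorem \ref{thm:CFG} fails in characteristic zero. Let the odd additive supergroup, whose even subgroup is trivial, act on $k[x] \otimes \Lambda(\xi)$ through the derivation $\xi\,\partial/\partial x$. The invariants are $k \oplus \xi k[x]$, which is not a finitely generated algebra.
\end{remark}

\end{document}
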